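\documentclass[10pt]{article}

\title{On the Baum--Connes Conjecture for CAT(0) groups\\ and groups acting on bolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cala}{{\cal A}}
\newcommand{\calp}{{\cal P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Baum--Connes Conjecture}

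Our subject is the topological $K$-theory
\[
K_*(C^*_r\Gamma), \qquad *=0,1,
\]
of the reduced $C^*$-algebra of a countable discrete group $\Gamma$. Index theory provides an assembly map into these groups. Its source is the equivariant $K$-homology of the classifying space for proper actions, which can often be computed by topological means.

\begin{conjecture}[Baum--Connes Conjecture for $\Gamma$, \cite{BCH}]\label{bc}
The assembly map
\[
\mu_r\colon K^\Gamma_*(\underline{E}\Gamma)\to K_*(C^*_r\Gamma)
\]
is an isomorphism.
\end{conjecture}

See \cite{Valette} for a recent account. The conjecture holds for groups with the Haagerup property \cite{HK} and for hyperbolic groups \cite{Laf,MY}. Counterexamples were announced in September 2026 \cite{OAI}, so the question is now for which groups it holds.

A natural class to consider is that of CAT(0) groups, i.e.\ groups acting properly and cocompactly by isometries on a proper CAT(0) space. Here the algebraic counterpart of the conjecture is settled. Bartels, Farrell, Jones and Reich \cite{BFJR} treated closed negatively curved manifolds in low degrees over arbitrary rings, and Bartels--L\"uck \cite{BL} and Wegner \cite{Wegner} reached all CAT(0) groups. On the analytic side Kasparov and Skandalis \cite{KS} proved that $\mu_r$ is injective. They work with a coarse form of non-positive curvature.

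\begin{definition}[\cite{KS,MY}]\label{bolic}
A metric space $X$ is \emph{uniformly locally finite} if for each $\rho$ the balls of radius $\rho$ have bounded cardinality. It is \emph{weakly geodesic} if there is $\delta_0$ such that for all $x,y$ and $t\in[0,d(x,y)]$ some $z$ satisfies $d(x,z)\le t+\delta_0$ and $d(z,y)\le d(x,y)-t+\delta_0$. It is \emph{strongly bolic} if the following conditions hold.
\begin{enumerate}
\item[(B1)] For all $r,\epsilon>0$ there is $R$ such that $d(x,x')+d(y,y')\le r$ and $d(x,y)+d(x',y')\ge R$ imply
\[
d(x,y')+d(x',y)\le d(x,y)+d(x',y')+\epsilon .
\]
\item[(B2)] There are $\delta_0>0$ and a map $m\colon X\times X\to X$ such that for all $x,y,z$
\[
2\,d(m(x,y),z)\le \sqrt{2d(x,z)^2+2d(y,z)^2-d(x,y)^2}+4\delta_0 .
\]
\end{enumerate}
\end{definition}

Lafforgue \cite{Laf} proved Conjecture~\ref{bc} for groups which act properly on a space with these three properties and which in addition have the rapid decay property (RD). This property asks for an estimate
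\[
\|f\|_r\le C(1+R)^C\|f\|_2
\]
for functions $f$ supported in the ball of radius $R$, where $\|f\|_r$ is the norm in $C^*_r\Gamma$.

It is the hypothesis (RD) which has limited the range of Lafforgue's theorem. It was verified for cocompact lattices in $SL_3$ over a local field and some related groups \cite{RRS,LafRD,Chatterji}, and for cocompactly cubulated groups and groups hyperbolic relative to subgroups of polynomial growth \cite{CR}. The recent work \cite{Lajoinie} on relatively hyperbolic groups also goes through Lafforgue's theorem. These results cover neither the fundamental groups of all closed non-positively curved manifolds nor the cocompact lattices in $SL_4(\IR)$.

\subsection{Main Results and Corollaries}

We show that (RD) can be replaced by a bound on the orders of the stabilizers. For a proper action such a bound is automatic if there are finitely many orbits or if the group is torsion free.

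\begin{theorem}\label{main}
Let $\Gamma$ act by isometries on a uniformly locally finite, weakly geodesic, strongly bolic metric space. Suppose that the point stabilizers are finite of bounded order. Then the Baum--Connes Conjecture holds for $\Gamma$.
\end{theorem}

The new ingredient is the following inequality. It holds for \emph{roughly convex} spaces, see Definition~\ref{convex}. Every uniformly locally finite space satisfying (B2) is roughly convex.

\begin{theorem}\label{decay}
Let $\Gamma$ act by isometries on a roughly convex space $X$, with point stabilizers of bounded finite order, and let $o\in X$. There is a constant $C$ such that
\[
\|f\|_r\le \exp\Bigl(\frac{CR}{\sqrt{\log R}}\Bigr)\,\|f\|_2
\]
for all $R\ge2$ and all $f\in\IC\Gamma$ supported in $\{g\mid d(o,go)\le R\}$.
\end{theorem}

In particular $\Gamma$ has subexponential decay in the sense of \cite{EPT}. Theorem~\ref{decay} is proven in Section~\ref{sec_decay} and Theorem~\ref{main} in Section~\ref{sec_bij}.

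\begin{corollary}\label{cat0}
The Baum--Connes Conjecture holds for every CAT(0) group and for all of its subgroups. More generally, it holds for $\Gamma$ whenever $\Gamma$ acts by isometries on a CAT(0) space, not necessarily proper, which contains an invariant, coarsely dense, uniformly locally finite subset $X$ with stabilizers of bounded finite order.
\end{corollary}

\begin{proof}
For a CAT(0) group let $X$ be an orbit. The same $X$ serves for its subgroups, so it suffices to prove the second statement. Approximating points on geodesics by points of $X$ shows that $X$ is weakly geodesic and, by the CAT(0) inequality, satisfies (B2). In a CAT(0) quadrilateral the sum of the squares of the diagonals is at most that of the sides. For $d(x,x')+d(y,y')\le r$ this gives
\[
\bigl(d(x,y')+d(x',y)\bigr)^2\le\bigl(d(x,y)+d(x',y')\bigr)^2+3r^2,
\]
and (B1) follows. Now apply Theorem~\ref{main}.
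\end{proof}

\begin{corollary}
The Baum--Connes Conjecture holds for the following groups and their subgroups:
\begin{enumerate}
\item fundamental groups of closed Riemannian manifolds of non-positive sectional curvature;
\item cocompact lattices in finite products of semisimple algebraic groups over local fields;
\item discrete subgroups of $SL_n(\IQ_p)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two classes consist of CAT(0) groups. For the third use the vertex set of the Bruhat--Tits building. The stabilizers are conjugate to finite subgroups of $GL_n(\IZ_p)$, and this group has a torsion free subgroup of finite index.
\end{proof}

\begin{corollary}[Kadison--Kaplansky Conjecture]
Let $\Gamma$ be a torsion free group as in Theorem~\ref{main}, for example a torsion free CAT(0) group. Then $0$ and $1$ are the only idempotents in $C^*_r\Gamma$.
\end{corollary}

\begin{proof}
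This is a consequence of the surjectivity of $\mu_r$, see \cite[4.1]{Valette}.
\end{proof}

Theorem~\ref{decay} needs no strict convexity and therefore applies to further groups.

\begin{corollary}
Groups acting properly and cocompactly by isometries on a proper Busemann space or on a proper injective metric space satisfy the inequality of Theorem~\ref{decay}. This includes all Helly groups.
\end{corollary}

\begin{proof}
Both kinds of spaces have conical bicombings, see \cite{Lang} for the injective case. So Lemma~\ref{conical} applies to an orbit. Helly groups act in this way on injective spaces by \cite{Helly}.
\end{proof}

We do not obtain the polynomial bound (RD), nor the conjecture with coefficients. Non-uniform lattices such as $SL_3(\IZ)$ are not covered. Also, Lafforgue's own definition of strong bolicity permits a weaker form of (B2), which we do not treat.

\subsection{A brief outline}

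Our argument loosely resembles that of \cite{BFJR}. There an automorphism with a large bound is transferred to a space of geodesics and pushed along the flow until it is controlled up to long and thin sets. In the injectivity part of that paper control is regained by a contraction along geodesics, at the expense of equivariance. We use the idea of gaining control along geodesics in one step of estimating the norm of an operator. No theorem of \cite{BFJR} is needed. The argument has three parts.

{\bf First part.}
In Section~\ref{sec_transfer} a function $f\ge0$ is transferred to a measure on the paths in a finite subset of $\Gamma$. This subset is chosen so that the resulting Markov chain has a spectral gap, of order $K^{-2}$ say. We single out the \emph{thick} sets of paths. They are closed under intersection and satisfy a pigeonhole principle. It is essential that this works with paths of length $O(K)$, although the relaxation time of the chain may be of order $K^2$.

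{\bf Second part.}
In Section~\ref{sec_geometry} we attach to each path, equivariantly, a \emph{hull} in $X$. Hulls are long but thin: they have only polynomially many points. The Squeezing Theorem~\ref{squeezing} says that the hulls of a thick set of paths all meet one ball of a fixed radius. If this failed, we could contract suitable hull points towards each $a\in X$ and obtain a coarse vector field on $X$ which points inwards and has no zero. The Lefschetz fixed point theorem forbids this.

{\bf Third part.}
Only polynomially many translates of a hull can meet a given ball. This yields a lower bound for $\ell^2$-norms of convolution powers of $f$. Each single value of $K$ gives only an exponential estimate. In Section~\ref{sec_decay} we show that the losses for $K=1,2,4,\dots$ are square summable, so that one of them is small. Section~\ref{sec_bij} passes to $K$-theory.

\subsection{Some conventions and notations}

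Balls $B(a,\rho)$ are closed. For a finite set $Y$ we write $\Delta(Y)$ for the simplex of probability measures on $Y$. The Rips complex $P_\delta(X)$ is the union of the $\Delta(Y)$ with $Y\subset X$ and $\diam Y\le\delta$. In Sections~\ref{sec_transfer} to~\ref{sec_decay} we fix $\Gamma$, $X$ and $o$ as in Theorem~\ref{decay}, and $b$ is a bound for the orders of the stabilizers. The letter $C$ denotes positive constants which depend only on $X$ and $b$ and may change from line to line.

\subsection{Acknowledgments}

Besides \cite{BFJR} and \cite{Laf}, the following sources supplied ideas. Bounding convolution operators by attaching a small set of centers to a configuration goes back to Haagerup \cite{Haagerup}; see \cite{CR,Sapir} for general formulations. Chebyshev polynomials were used to convert a spectral gap $K^{-2}$ into a distance of order $K$ in \cite{CFM}, compare also \cite{Carne}. The numbers $\lambda_j$ below are a version of the spectral profile \cite{GMT}, and Lemma~\ref{chain} is the classical nodal domain argument. Theorem~\ref{squeezing} is a relative of the selection theorems of B\'ar\'any \cite{Barany} and Gromov \cite{Gromov}, with independent points replaced by points on a short path. Spectral gaps relative to cocompact CAT(0) spaces were studied in \cite{Toyoda}. That subexponential decay might replace (RD) in Lafforgue's work was suggested in \cite{EPT}, and the argument for Proposition~\ref{sameK} is standard, see \cite{Laf,Nica}.

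\section{Preparations}

\subsection{Roughly convex spaces}

Let $Y$ be a finite subset of a metric space $X$. We call $x\in X$ an \emph{$\eta$-combination} of $Y$ if there is $t\in\Delta(Y)$ with
\[
d(x,z)\le\sum_{y\in Y}t_y\,d(y,z)+\eta\qquad\mbox{for all }z\in X .
\]

\begin{definition}\label{convex}
A uniformly locally finite metric space $X$ is \emph{roughly convex} if there is $\delta\ge1$ with the following properties.
\begin{enumerate}
\item[(C1)] For all $x,y$ there is a point $m(x,y)$ such that for all $z$
\[
d(m(x,y),z)\le\tfrac12 d(x,z)+\tfrac12 d(y,z)+\delta .
\]
\item[(C2)] For every finite $Y\subset X$ there is a continuous map $\beta\colon\Delta(Y)\to P_\delta(X)$ such that for each $t$ every point of $\supp\beta(t)$ is a $\delta\log(2+\diam\supp t)$-combination of $\supp t$.
\end{enumerate}
\end{definition}

Neither $m$ nor $\beta$ has to be equivariant. By repeated bisection, (C1) joins any two points at distance at most $\rho$, $\rho\ge1$, by a chain of at most $2\rho$ steps of length at most $2\delta+1$. Hence balls grow at most exponentially. In the situation of Theorem~\ref{decay} we can therefore fix an integer $L\ge1$ with
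\begin{equation}\label{growth}
\#\{g\in\Gamma\mid d(go,a)\le\rho\}\le2^{L\rho}\qquad\mbox{for all }a\in X,\ \rho\ge1 .
\end{equation}

\subsection{Examples}

\begin{lemma}\label{b2convex}
A uniformly locally finite space satisfying (B2) is roughly convex.
\end{lemma}

\begin{proof}
Since $|d(x,z)-d(y,z)|\le d(x,y)$, the square root in (B2) is at most $d(x,z)+d(y,z)$. So (C1) holds with constant $2\delta_0$.

For (C2) put $r=120\delta_0$. We define maps $g_k$ from the vertex set of the $k$-th barycentric subdivision of $\Delta(Y)$ to $X$. Let $g_0$ be the inclusion. Let $\sigma$ be a simplex of the $k$-th subdivision with barycenter $\hat\sigma$, and let $D$ be the diameter of the image $g_k(\sigma)$ of its vertex set. If $D\le r$, let $g_{k+1}(\hat\sigma)$ be any point of $g_k(\sigma)$. Otherwise let $g_{k+1}(\hat\sigma)=m(x,y)$, where $x,y\in g_k(\sigma)$ and $d(x,y)=D$.

Let $\tau$ be a face of $\sigma$. In the first case $g_{k+1}(\hat\tau)$ also lies in $g_k(\sigma)$. In the second case (B2) shows that every point of $g_k(\sigma)$ is within $\frac{\sqrt3}{2}D+2\delta_0$ of $g_{k+1}(\hat\sigma)$. As $g_{k+1}(\hat\tau)$ is such a point or the value of $m$ on two such points,
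\[
d\bigl(g_{k+1}(\hat\tau),g_{k+1}(\hat\sigma)\bigr)\le\tfrac{\sqrt3}{2}D+4\delta_0\le0.9\,D .
\]
Consequently, for $Y'\subset Y$, the simplices of the $k$-th subdivision of $\Delta(Y')$ have images of diameter at most $\max\{r,\,0.9^k\diam Y'\}$. So new image points arise over $\Delta(Y')$ only during the first $O(\log(2+\diam Y'))$ steps. By (C1) those arising in step $k$ are $2\delta_0k$-combinations of $Y'$. For large $k$ the map $g_k$ extends to a simplicial map $\beta$ into $P_r(X)$, and this map satisfies (C2) for some $\delta$ depending only on $\delta_0$.
\end{proof}

A \emph{conical bicombing} on a metric space $Z$ is a choice of constant speed geodesics $c_{x,y}\colon[0,1]\to Z$ from $x$ to $y$ with
\[
d(c_{x,y}(u),c_{x',y'}(u))\le(1-u)\,d(x,x')+u\,d(y,y').
\]

\begin{lemma}\label{conical}
A coarsely dense, uniformly locally finite subset $X$ of a space $Z$ with a conical bicombing is roughly convex.
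\end{lemma}

\begin{proof}
Let $X$ be $r$-dense, $r>0$. Order $Y$ and cone off one point after the other along the bicombing. This gives a continuous map $\beta_0\colon\Delta(Y)\to Z$ with $d(\beta_0(t),z)\le\sum t_y d(y,z)$ for all $z$. Condition (C1) follows from the case of two points. For (C2) compose $\beta_0$ with the map $Z\to P_{4r}(X)$ which sends $z$ to the probability measure proportional to $x\mapsto\max\{0,2r-d(x,z)\}$.
\end{proof}

\section{The transfer}\label{sec_transfer}

\subsection{From convolution operators to paths}\label{profile}

\begin{definition}
Let $K\ge1$ be an integer. A \emph{$K$-chain} consists of a finite set $A\subset\Gamma$, a probability measure $\pi$ on $A$ of full support, and a Markov kernel $M$ on $A$ which is self-adjoint on $\ell^2(A,\pi)$ and whose spectrum on the orthogonal complement of the constants lies in $[-1,1-\frac1{2K^2}]$.

A \emph{path} of length $n\ge0$ is a sequence $w=(x_0,\dots,x_n)$ in $A$ whose \emph{weight}
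\[
\mu(w)=\pi(x_0)M(x_0,x_1)\cdots M(x_{n-1},x_n)
\]
is positive.
\end{definition}

Call $f\in\IC\Gamma$ \emph{normalized} if $f\ge0$, $f(g)=f(g^{-1})$, $f(e)>0$ and $\|f\|_r=1$. For such an $f$ the symmetric matrix $F(x,y)=f(x^{-1}y)$ acts on $\ell^2\Gamma$ by $F\xi=\xi*f$ and has norm $1$. For $j\ge0$ let $\lambda_j$ be the supremum of the norms of the submatrices $F_A=F|_{A\times A}$ with $\#A\le2^j$. Since $F\ge0$ entrywise, the norm of $F_A$ is its largest eigenvalue. We have $f(e)=\lambda_0\le\lambda_1\le\dots$ and $\lambda_j\to1$. Put
\[
\gamma_j=\log(\lambda_j/\lambda_{j-1})\quad(j\ge1),\qquad c_j=-\log\lambda_j=\sum_{i>j}\gamma_i\quad(j\ge0).
\]

\begin{lemma}\label{chain}
Let $f$ be normalized and $\gamma_j\ge K^{-2}$. Then there are a $K$-chain on some set $A$ and a positive unit vector $\varphi\in\ell^2(A)$ such that
\begin{equation}\label{weight}
\mu(x_0,\dots,x_n)=\lambda_j^{-n}\,\varphi(x_0)\varphi(x_n)\prod_{i=1}^nf(x_{i-1}^{-1}x_i).
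\end{equation}
\end{lemma}

\begin{proof}
In the definition of $\lambda_j$ it suffices to consider sets $A$ for which $F_A$ is irreducible. There are finitely many of these up to left translation, so one of them realizes $\lambda_j$. Let $\varphi$ be its Perron--Frobenius unit eigenvector. Put $\pi=\varphi^2$ and $M(x,y)=F(x,y)\varphi(y)/(\lambda_j\varphi(x))$. Then (\ref{weight}) holds, and $M$ is unitarily equivalent to $F_A/\lambda_j$.

Let $\psi\perp\varphi$ be a real eigenvector of $F_A$ with eigenvalue $\lambda$. It takes both signs. Replacing $\psi$ by $-\psi$ if necessary, we may assume that its positive part $\psi_+$ is supported on at most $2^{j-1}$ points. Since
$\langle F_A\psi_+,\psi_+\rangle\ge\langle F_A\psi,\psi_+\rangle=\lambda\|\psi_+\|_2^2$,
we get $\lambda\le\lambda_{j-1}$. Finally
\begin{equation}\label{gap}
\lambda_{j-1}/\lambda_j\le e^{-1/K^2}\le1-\frac1{2K^2}.\qedhere
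\end{equation}
\end{proof}

\subsection{Thick sets of paths}

Fix a $K$-chain. A measure on a finite set of paths has an initial and a terminal distribution, namely its images under $w\mapsto x_0$ and $w\mapsto x_n$.

\begin{definition}
Let $q\ge1$ be an integer. A set $\calp$ of paths is \emph{$q$-thick} if there is a measure $\nu$ on the paths in $\calp$ of length at most $qK$ such that
\begin{enumerate}
\item the total mass of $\nu$ is at least $1/q$,
\item $\nu(w)\le e^{qK}\mu(w)$ for all $w$,
\item the initial and the terminal distribution of $\nu$ are pointwise at most $\pi$.
\end{enumerate}
We call $\calp$ \emph{saturated} if it is closed under extending paths at either end.
\end{definition}

\begin{remark}\label{pigeon}
Thickness is preserved if $\calp$ or $q$ is enlarged. The set of all paths is $1$-thick, as the measure $\pi$ on the paths of length $0$ shows. If a $q$-thick set is covered by $n$ sets, then one of them is $nq$-thick.
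\end{remark}

\begin{proposition}\label{intersection}
If $\calp$ and $\calp'$ are saturated and $q$-thick, then $\calp\cap\calp'$ is $32q^2$-thick.
\end{proposition}

\begin{proof}
Let $\nu$ and $\nu'$ be measures as in the definition. Let $\alpha$ be the terminal distribution of $\nu$ and $\alpha'$ the initial distribution of $\nu'$. Remove from $\nu$ the paths ending at points $x$ with $\alpha(x)<\pi(x)/(2q)$, and treat $\nu'$ and $\alpha'$ likewise. Both measures now have mass at least $1/(2q)$, and $\alpha$ and $\alpha'$ are at least $\pi/(2q)$ on their supports. We will connect $\alpha$ to $\alpha'$ by short paths.

Let $\ell=8qK$ and $\epsilon=1/(2K^2)$. With the Chebyshev polynomial $T_\ell$ put
\[
Q(x)=T_\ell(x+\epsilon)/T_\ell(1+\epsilon)=\sum_{n=0}^\ell Q_nx^n .
\]
We have $T_\ell(1+\epsilon)\ge\frac12(1+\sqrt{2\epsilon})^\ell\ge2^{8q-1}\ge32q^2$. So $Q(1)=1$ and $|Q|\le1/(32q^2)$ on $[-1,1-\epsilon]$. The recursion $T_{n+1}(x)=2xT_n(x)-T_{n-1}(x)$ gives $\sum|Q_n|\le4^\ell$. For a path $v$ of length $n\le\ell$ let $\omega(v)=|Q_n|\mu(v)$. For $S,S'\subset A$ the $\omega$-mass of the paths from $S$ to $S'$ is at least
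\begin{equation}\label{cheb}
\langle1_S,Q(M)1_{S'}\rangle_\pi\ge\pi(S)\pi(S')-\frac1{32q^2}.
\end{equation}

Among the measures $\kappa\le\omega$ with initial distribution at most $\alpha$ and terminal distribution at most $\alpha'$ choose one of maximal mass. We claim that this mass is at least $1/(32q^2)$. We may assume that it is less than $1/(4q)$. Let $S$ be the set where the initial distribution of $\kappa$ is strictly less than $\alpha$, and $S'$ the set where the terminal distribution is strictly less than $\alpha'$. Then $\pi(S)\ge\alpha(S)\ge1/(4q)$, and likewise for $S'$. By maximality $\kappa=\omega$ on all paths from $S$ to $S'$, and the claim follows from (\ref{cheb}).

Consider triples $(u,v,u')$ from the supports of $\nu$, $\kappa$, $\nu'$ such that $v$ runs from the endpoint $x$ of $u$ to the starting point $y$ of $u'$. Give such a triple the mass
\[
\frac{\nu(u)\,\kappa(v)\,\nu'(u')}{\alpha(x)\,\alpha'(y)},
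\]
and let $\nu''$ be the image of this measure under concatenation. It lives on paths in $\calp\cap\calp'$ of length at most $10qK$ and has the same mass as $\kappa$. The marginals on $u$ and $u'$ are at most $\nu$ and $\nu'$, so the initial and terminal distributions of $\nu''$ are at most $\pi$. Finally $\mu(uvu')=\mu(u)\mu(v)\mu(u')/(\pi(x)\pi(y))$, and a path comes from at most $(qK+1)^2$ triples. Hence
\[
\nu''\le(qK+1)^2(2q)^2e^{2qK}4^{\ell}\mu\le e^{18qK}\mu .\qedhere
\]
\end{proof}

\section{Geometric preparations needed for squeezing}\label{sec_geometry}

Let $\delta$ be as in Definition~\ref{convex}, and let $J$ be the largest cardinality of a subset of $X$ of diameter at most $\delta$. We fix $s$ so large that
\begin{equation}\label{choice}
5^{-J}s>\eta+5\delta,\qquad\mbox{where }\eta=\delta\log(2+2s+5\delta).
\end{equation}

\subsection{Contracting towards a point}

\begin{lemma}\label{contract}
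Let $d(a,z)>s$. There are $p\in X$ and $\theta\in(0,1)$ such that $s/2<\theta\,d(a,z)\le s$ and
\[
d(p,y)\le(1-\theta)\,d(a,y)+\theta\,d(z,y)+2\delta\qquad\mbox{for all }y\in X .
\]
In particular $d(p,a)\le s+2\delta$ and $d(p,z)\le d(a,z)-s/2+2\delta$.
\end{lemma}

\begin{proof}
Put $z_0=z$ and $z_{i+1}=m(a,z_i)$. By induction $z_i$ satisfies the displayed inequality with $\theta=2^{-i}$. Take the least $i$ with $2^{-i}d(a,z)\le s$.
\end{proof}

For $a\in X$ we partition $X-B(a,s)$ into \emph{sectors at $a$}. Two points $y$ lie in the same sector if they define the same function
\[
B(a,2s)\to\IZ,\qquad p\mapsto\lfloor d(p,y)-d(a,y)\rfloor .
\]
So for $p\in B(a,2s)$ the quantity $d(p,y)-d(a,y)$ varies by less than $1$ on each sector. Since $X$ is uniformly locally finite, there is $N\ge1$ such that there are at most $N$ sectors at every point.

\subsection{Hulls}

\begin{lemma}\label{hull}
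One can assign to each finite non-empty $S\subset X$ a finite set $h(S)\supset S$ with the following properties.
\begin{enumerate}
\item $h(gS)=gh(S)$ for $g\in\Gamma$, and $h(S)\subset h(S')$ for $S\subset S'$.
\item $\diam h(S)\le5\diam S$ and $\#h(S)\le\#S+b\,(\#S)^N(3\diam S+1)^N$.
\item For all $y_1,\dots,y_N\in S$ and $a\in X$ there is $z\in h(S)$ such that $d(z,y_i)\le d(a,y_i)+1$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf y=(y_1,\dots,y_N)\in X^N$ and $D=\diam\{y_1,\dots,y_N\}$. The map $z\mapsto(\lfloor d(z,y_i)\rfloor)_i$ takes at most $(3D+1)^N$ values on $B(y_1,2D)$. For one tuple $\mathbf y$ in each $\Gamma$-orbit choose a point of this ball for each value, and let $Z(\mathbf y)$ be the union of the orbits of these points under the stabilizer of $\mathbf y$. Put $Z(g\mathbf y)=gZ(\mathbf y)$ and
\[
h(S)=S\cup\bigcup_{\mathbf y\in S^N}Z(\mathbf y).
\]
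The first two properties are clear. For the third, if $a\in B(y_1,2D)$, take $z\in Z(\mathbf y)$ with the same value as $a$. Otherwise $d(a,y_i)>D$ for all $i$, and $z=y_1$ will do.
\end{proof}

For a sequence $w=(x_0,\dots,x_n)$ in $\Gamma$ we define its \emph{$i$-th hull} by iteration:
\[
H_i(w)=h^i(\{x_0o,\dots,x_no\}).
\]

\subsection{A fixed point lemma}

\begin{lemma}\label{fixed}
Let $p\colon X\to X$ be a map with $d(a,p(a))\le s+2\delta$ for all $a$. Suppose that $p(B(o,\rho))\subset B(o,\rho-\eta-1)$ for all sufficiently large $\rho$. Then there is a set $\sigma\subset X$ of diameter at most $\delta$ which contains an $\eta$-combination of $p(\sigma)$.
\end{lemma}

\begin{proof}
Fix $\rho$ such that the hypothesis holds from $\rho$ on. Let $\rho'=\rho+\delta\log(2+2\rho)$ and $Y=B(o,\rho')$. Then $p$ induces an affine map $p_*\colon\Delta(Y)\to\Delta(Y)$. With $\beta$ as in (C2) put $\Phi=\beta\circ p_*$. Write $P(u)$ for the finite complex $P_\delta(B(o,u))$.

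If $t\in P(u)$ with $\rho\le u\le\rho'$, then $\supp p_*t$ has diameter at most $2s+5\delta$ and lies in $B(o,u-\eta-1)$. So the points of $\supp\Phi(t)$ are $\eta$-combinations of $p(\supp t)$, and $\Phi(P(u))\subset P(u-1)$. By (C2) we also have $\Phi(\Delta(B(o,\rho)))\subset P(\rho')$.

Thus $\Phi$ restricts to a self-map of $P(\rho)$, and some power of this map extends to a map $\Delta(B(o,\rho))\to P(\rho)$. It therefore acts nilpotently on reduced rational homology, and its Lefschetz number is $1$. Let $\sigma$ be the support of a fixed point.
\end{proof}

\section{A Squeezing Theorem}

Given a $K$-chain and $U\subset X$, let $\calp_i(U)$ be the set of paths $w$ for which $H_i(w)$ meets $U$. This set is saturated and increases with $i$ and $U$.

\begin{theorem}[Squeezing]\label{squeezing}
There is an integer $q\ge2$, depending only on $X$, with the following property. For every $K$ and every $K$-chain there is $a\in X$ such that $\calp_{2N}(B(a,s))$ is $q$-thick.
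\end{theorem}

\begin{proof}
Let $\Theta(q)=32q^2$ and let $\Theta^N$ be its $N$-th iterate. Put
\[
q_0=N+1,\qquad q_{i+1}=(N+1)^J\,\Theta^N(q_i),\qquad q=q_{2N}.
\]
Say that $U\subset X$ is \emph{reached at level $i$} if $\calp_i(U)$ is $q_i$-thick. This property passes to larger sets and to higher levels. Suppose that the theorem fails for some chain. Then no ball $B(a,s)$ is reached at any level $i\le2N$. Choose $\rho_0$ such that the finite set $h^{2N}(Ao)$ lies in $B(o,\rho_0)$. All hulls used below lie in this ball.

\medskip
{\bf Step 1. Stable sectors.}
Let $I_i(a)$ be the set of sectors at $a$ which are reached at level $i$. The ball $B(a,s)$ and the sectors at $a$ cover $X$, so $I_0(a)\ne\emptyset$ by Remark~\ref{pigeon}. The sets $I_0(a)\subset I_2(a)\subset\dots\subset I_{2N}(a)$ have at most $N$ elements. Hence we can fix $i(a)\le2N-2$ with
\[
I_{i(a)}(a)=I_{i(a)+2}(a).
\]
We call the members of this set the \emph{stable} sectors at $a$.

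\medskip
{\bf Step 2. Contraction.}
We construct for each $a$ a point $p(a)$ and a sector $V(a)$ at $a$, reached at level $i(a)+1$, such that
\begin{align}
d(p(a),y)&\le d(a,y)+4\delta&&\mbox{for $y$ in any stable sector at $a$,}\label{stable}\\
d(p(a),y)&\le d(a,y)-s/2+4\delta&&\mbox{for }y\in V(a).\label{descent}
\end{align}
Write $i=i(a)$. By Proposition~\ref{intersection} the intersection $\calp$ of the sets $\calp_i(U)$, $U\in I_i(a)$, is $\Theta^N(q_i)$-thick. For $w\in\calp$ choose points $y_U\in H_i(w)\cap U$. Lemma~\ref{hull} provides $z_w\in H_{i+1}(w)$ with $d(z_w,y_U)\le d(a,y_U)+1$ for all $U\in I_i(a)$.

Divide $\calp$ into at most $N+1$ parts according to whether $z_w$ lies in $B(a,s)$ or in one of the sectors at $a$. One part is $q_{i+1}$-thick. Since $B(a,s)$ is not reached, this part belongs to a sector $V(a)$, which is then reached at level $i+1$. Fix a path $w$ in this part, put $z=z_w$, and let $p(a)$ and $\theta$ be given by Lemma~\ref{contract} for $a$ and $z$. Then $d(a,p(a))\le s+2\delta\le2s$ and
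\[
d(p(a),y_U)\le d(a,y_U)+1+2\delta,\qquad d(p(a),z)\le d(a,z)-s/2+2\delta .
\]
Passing to another point of the same sector costs less than $1\le\delta$. This proves (\ref{stable}) and (\ref{descent}).

\medskip
{\bf Step 3. Applying the fixed point lemma.}
The point $z$ of Step~2 lies in $B(o,\rho_0)$. If $d(a,o)\ge3\rho_0$, then $d(a,z)\le2(d(a,o)-\rho_0)$, and Lemma~\ref{contract} gives
\[
d(p(a),o)\le d(a,o)-\theta\,(d(a,o)-\rho_0)+2\delta\le d(a,o)-s/4+2\delta .
\]
For all other $a$ we have $d(p(a),o)\le3\rho_0+s+2\delta$. By (\ref{choice}), $s/4-2\delta\ge\eta+1$, so Lemma~\ref{fixed} applies. We obtain a set $\sigma=\{a_1,\dots,a_n\}$ of diameter at most $\delta$, with $n\le J$, a point $x\in\sigma$ and a probability vector $(t_l)$ such that
\begin{equation}\label{comb}
d(x,y)\le\sum_{l=1}^nt_l\,d(p(a_l),y)+\eta\qquad\mbox{for all }y\in X .
\end{equation}

\medskip
{\bf Step 4. The contradiction.}
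Number the points so that $i(a_1)\le\dots\le i(a_n)$. Since $\sum_{l=1}^J4\cdot5^{l-J-1}<1$, there is a least $j$ with $t_j\ge4\cdot5^{j-J-1}$. It satisfies
\begin{equation}\label{weights}
\sum_{l<j}t_l\le t_j/4\qquad\mbox{and}\qquad t_j/4\ge5^{-J}.
\end{equation}
For each $l>j$ the ball $B(a_l,s)$ and the sectors at $a_l$ partition $X$. Together these partitions cut $V(a_j)$ into at most $(N+1)^J$ pieces. By Remark~\ref{pigeon} one piece $W$ is reached at level $i(a_j)+2$. In particular $W$ is not empty. For $l>j$ it is also reached at level $i(a_l)+2$. So it does not lie in $B(a_l,s)$, and by Step~1 the sector at $a_l$ which contains it is stable.

Let $y\in W$. In (\ref{comb}) use the triangle inequality for $l<j$, use (\ref{descent}) for $l=j$, and use (\ref{stable}) for $l>j$. As $d(a_l,y)\le d(x,y)+\delta$, we get
\[
d(x,y)\le d(x,y)+5\delta+\eta+s\sum_{l<j}t_l-\frac s2\,t_j .
\]
By (\ref{weights}) this implies $5^{-J}s\le\eta+5\delta$, contrary to (\ref{choice}).
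\end{proof}

\section{Subexponential decay}\label{sec_decay}

Let $R\ge4$ be an integer and let $f$ be normalized and supported in $\{g\mid d(o,go)\le R\}$. We use the numbers $\lambda_j$, $\gamma_j$, $c_j$ of Subsection~\ref{profile} and put
\[
E(n)=-\log\|f^{*n}\|_2 .
\]
Since $\|f\|_r=1$, the function $E$ is non-decreasing. More precisely, by (\ref{growth}) both $f^{*(t-1)}$ and $f^{*t}=Ff^{*(t-1)}$ are supported in one set with at most $2^{LtR}$ elements. So $\|f^{*t}\|_2\le\lambda_{LtR}\|f^{*(t-1)}\|_2$, and therefore
\begin{equation}\label{lower}
E(n)\ge\sum_{t=1}^nc_{LtR}=\sum_{j\ge1}\gamma_j\cdot\#\{t\mid1\le t\le n,\ LtR<j\}.
\end{equation}
The Squeezing Theorem gives a bound in the other direction.

\begin{proposition}\label{upper}
Let $K\ge1$ be an integer and suppose $\gamma_j\ge K^{-2}$. With $q$ as in Theorem~\ref{squeezing} we have
\begin{enumerate}
\item[(i)] $j\le CKR$,
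\item[(ii)] $E(qK)\le qKc_j+C(K+\log R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the $K$-chain from Lemma~\ref{chain} and the point $a$ from Theorem~\ref{squeezing}. Write $\calp=\calp_{2N}(B(a,s))$, $H=H_{2N}$ and $n=qK$. Consecutive entries $x,y$ of a path satisfy $d(xo,yo)\le R$. By Lemma~\ref{hull} a path $w$ of length at most $n$ has
\[
\diam H(w)\le5^{2N}nR\qquad\mbox{and}\qquad\#H(w)\le(KR)^C .
\]

(i) Put $\rho=5^{2N}nR+s$. A path in $\calp$ of length at most $n$ starts at a point $x$ with $d(xo,a)\le\rho$. By thickness these points have $\pi$-measure at least $1/q$. Define $\chi\colon A\to[0,1]$ by
\[
\chi(x)=\max\Bigl\{0,\ \min\Bigl\{1,\ 1-\frac{d(xo,a)-\rho}{nR}\Bigr\}\Bigr\}.
\]
Then $\langle\chi,\chi\rangle_\pi\ge1/q$ and
\[
\langle\chi,(1-M)\chi\rangle_\pi=\frac12\sum_{x,y}\pi(x)M(x,y)\bigl(\chi(x)-\chi(y)\bigr)^2\le\frac1{2q^2K^2}.
\]
So the Rayleigh quotient of $\chi\varphi$ for $F$ is at least $\lambda_j(1-\frac1{2qK^2})$. By (\ref{gap}) and $q\ge2$ this exceeds $\lambda_{j-1}$. Hence $\supp\chi$ has more than $2^{j-1}$ elements, and (\ref{growth}) gives $j-1<L(\rho+nR)$.

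(ii) By thickness, for some $n'\le n$ the paths of length $n'$ in $\calp$ have total weight at least $e^{-n}/(q(n+1))\ge e^{-CK}$. As $\calp$ is saturated, the same is true for length $n$.

Write a path of length $n$ as $(x,xg_1,\dots,xg_n)$ and put $g_0=e$. If it lies in $\calp$, then $x$ moves a point of $H(g_0,\dots,g_n)$ into $B(a,s)$. For fixed $g_1,\dots,g_n$ this leaves at most $b\cdot\#B(a,s)\cdot(KR)^C$ possibilities for $x$. Extend $\varphi$ by zero and put $\psi(g)=\max_x\varphi(x)\varphi(xg)$. Then
\[
\|\psi\|_2^2\le\sum_{x,g}\varphi(x)^2\varphi(xg)^2=1 .
\]
From (\ref{weight}) and the Cauchy--Schwarz inequality we obtain
\begin{align*}
e^{-CK}&\le(KR)^C\lambda_j^{-n}\sum_{g_1,\dots,g_n}\psi(g_n)\prod_{i=1}^nf(g_{i-1}^{-1}g_i)\\
&=(KR)^C\lambda_j^{-n}\langle\psi,f^{*n}\rangle\ \le\ (KR)^C\lambda_j^{-n}\|f^{*n}\|_2 .
\end{align*}
Taking logarithms proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
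We may assume that $R\ge4$ is an integer. Given $f_0\ne0$, the function
\[
f(g)=|f_0(g)|+|f_0(g^{-1})|+\|f_0\|_2\,1_{\{e\}}(g)
\]
satisfies $\|f_0\|_r\le\|f\|_r$ and $\|f\|_2\le3\|f_0\|_2$. After scaling it is normalized. So it suffices to show that $E(1)\le CR/\sqrt{\log R}$ for normalized $f$.

\medskip
{\bf Step 1. One inequality for each scale.}
For $i,k\ge0$ let
\[
S_i=\{j\ge1\mid4^{-i-1}\le\gamma_j<4^{-i}\},\qquad u_i=\frac{\#S_i}{2^iR},\qquad v_k=\sum_{i\ge k}2^{k-i}u_i .
\]
By Proposition~\ref{upper}(i) every $j\in S_i$ satisfies $j\le C2^iR$. Hence $u_i\le C$ and $v_k\le C$. We claim that
\begin{equation}\label{scale}
E(q2^k)\le qRv_k+C(2^k+\log R)\qquad\mbox{for all }k\ge0 .
\end{equation}
Let $j$ be the largest index with $\gamma_j\ge4^{-k}$, or $j=0$ if there is none. Then
\[
c_j\le\sum_{i\ge k}4^{-i}\#S_i=2^{-k}Rv_k .
\]
For $j\ge1$ the claim now follows from Proposition~\ref{upper}(ii) with $K=2^k$. For $j=0$ it follows from $E(n)\le nc_0$, which holds because $f^{*n}(e)\ge f(e)^n$.

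\medskip
{\bf Step 2. Square summability.}
Let $m=\lfloor\log_4R\rfloor\ge1$ and $n=q2^m$. As $2^m\le\sqrt R$, (\ref{scale}) gives $E(n)\le CR$. Let $j\in S_i$ with $i<m$, so that $j\le CnR$. If $j>LR$, then the coefficient of $\gamma_j$ in (\ref{lower}) is at least $\min\{n,j/(2LR)\}\ge j/(CR)$. So the sum of $j\gamma_j$ over these indices is at most $CR\cdot E(n)\le CR^2$. The indices $j\le LR$ in the sets $S_i$ have $\gamma_j<1$ and contribute at most $(LR)^2$. Thus
\[
\sum_{i<m}\ \sum_{j\in S_i}j\gamma_j\le CR^2 .
\]
Since $S_i$ is a set of positive integers, the inner sum is at least $4^{-i-1}(\#S_i)^2/2=R^2u_i^2/8$. We conclude that
\[
\sum_{i<m}u_i^2\le C .
\]

\medskip
{\bf Step 3. Choosing the scale.}
By Step~2, the Cauchy--Schwarz inequality and $u_i\le C$,
\[
\sum_{k<m}v_k\le2\sum_{i<m}u_i+\sum_{i\ge m}2^{m-i}u_i\le C\sqrt m .
\]
So $v_k\le C/\sqrt m$ for some $k<m$. For this $k$ the inequality (\ref{scale}) yields
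\[
E(1)\le E(q2^k)\le\frac{CR}{\sqrt m}+C(\sqrt R+\log R)\le\frac{CR}{\sqrt{\log R}} .\qedhere
\]
\end{proof}

\section{Bijectivity}\label{sec_bij}

An \emph{unconditional completion} of $\IC\Gamma$ is its completion for an algebra norm such that $|f|\le|f'|$ implies $\|f\|\le\|f'\|$. We use the following result, see \cite{Laf} and the summary in \cite[1.6]{LafICM}.

\begin{theorem}[Lafforgue]\label{lafforgue}
Let $\Gamma$ act properly by isometries on a uniformly locally finite, weakly geodesic, strongly bolic metric space. Then for every unconditional completion $\cala$ of $\IC\Gamma$ the assembly map $\mu_\cala\colon K^\Gamma_*(\underline E\Gamma)\to K_*(\cala)$ is an isomorphism. If $\|f^*\|_\cala=\|f\|_\cala\ge\|f\|_r$ for all $f\in\IC\Gamma$, then $\mu_r=\iota_*\circ\mu_\cala$, where $\iota\colon\cala\to C^*_r\Gamma$ is the natural map.
\end{theorem}

Let $\cala$ be the completion for the norm $\|f\|_\cala=\|\,|f|\,\|_r$. It is unconditional and satisfies the condition in the last sentence.

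\begin{proposition}\label{sameK}
For $\Gamma$ as in Theorem~\ref{decay} the map $\iota_*\colon K_*(\cala)\to K_*(C^*_r\Gamma)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $x\in M_n(\IC\Gamma)$. There is $R$ such that the entries $f$ of $x^k$ are supported in $\{g\mid d(o,go)\le kR\}$. By Theorem~\ref{decay} they satisfy
\[
\|f\|_r\le\|f\|_\cala\le e^{o(k)}\|f\|_2\le e^{o(k)}\|f\|_r .
\]
So $x$ has the same spectral radius in $M_n(\cala)$ and in $M_n(C^*_r\Gamma)$. If $x$ is invertible in the latter algebra, choose $y\in M_n(\IC\Gamma)$ with $\|1-xy\|_r<1$ and $\|1-yx\|_r<1$. These two elements have spectral radius less than $1$ in $M_n(\cala)$, so $x$ is invertible there as well. Thus every element of $M_n(\IC\Gamma)$ has the same spectrum in both algebras.

Let $\Omega\subset\IC$ be open. In each of the two algebras the elements with spectrum in $\Omega$ form an open set, and these two sets have the same intersection $O$ with the dense subspace $M_n(\IC\Gamma)$. By approximation, the path components of either set correspond bijectively to the classes of points of $O$ under polygonal paths in $O$. Hence $\iota$ induces a bijection on path components.

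For $\Omega=\IC-\{0\}$ this proves the statement for $K_1$. For $\Omega=\IC-\{z\mid{\rm Re}\,z=\frac12\}$ the holomorphic functional calculus deformation retracts our open sets onto the sets of idempotents, and we obtain the statement for $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The action is proper because balls and stabilizers are finite. The space is roughly convex by Lemma~\ref{b2convex}. By Theorem~\ref{lafforgue} and Proposition~\ref{sameK} both factors of $\mu_r=\iota_*\circ\mu_\cala$ are isomorphisms.
\end{proof}

\end{document}
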